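# Tilting vector bundles: the K-theory of a perfectoid space and of its tilt

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dorfsman-Hopkins compared line bundles on a perfectoid space $X$ with line bundles on its tilt $X^\flat$. We extend this comparison to all ranks at the level of K-theory. For every perfectoid Tate ring $R$ we construct a natural isomorphism of $\lambda$-rings $K_0(R^\flat)\cong K_0(R)$. For $X$ over a perfectoid field, we show that the reduced K-theory of $X^\flat$ is the homotopy limit, along multiplication by $p$, of that of $X$. On affinoids, in ranks larger than the dimension, we obtain a bijection between isomorphism classes of vector bundles.

## 1. Introduction

We write $\lim_p$ for the inverse limit along multiplication by $p$ (the homotopy limit, for spectra), and $\lim^1_p$ for its first derived functor.

### Previous results

The multiplicative map $f\mapsto f^\sharp$ induces $\theta_0:\operatorname{Pic}X^\flat\to\operatorname{Pic}X$. Since $p$ is invertible on $\operatorname{Pic}X^\flat$, this lifts to $\theta:\operatorname{Pic}X^\flat\to\lim_p\operatorname{Pic}X$.

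The main result of [DH1] is that $\theta$ is injective when $X$ lies over a perfectoid field, has a weakly ample line bundle, and has geometrically only constant functions. The best result known to me is the later exact sequence [DH2, Theorem 3.5], valid for all $X$:
$$0\to {\lim}^1_p\,\mathcal O(X)^\times\to\operatorname{Pic}X^\flat\xrightarrow{\ \theta\ }{\lim}_p\operatorname{Pic}X\to0.\tag{1}$$
Together with [BS2, §9], it gives $\operatorname{Pic}R^\flat\cong\operatorname{Pic}R$ for perfectoid algebras over a perfectoid field [DH2, Corollary 1.4]. Heuer [Heu] showed that $\operatorname{Pic}X$ need not be $p$-divisible, so the limit in (1) is necessary.

These results rest on applying $\sharp$ to a cocycle. This fails for matrices, because $\sharp$ is not additive. They therefore leave open the question that motivates [DH1]: how do vector bundles of higher rank behave under tilting?

There are two related lines of work. Antieau, Mathew and Morrow [AMM] study the $p$-adic K-theory of perfectoid rings. Vezzani [Vez] and Scholze [Sch2] prove tilting equivalences for motives. The latter concern étale-local, ball-invariant theories in which $p$ is invertible. I know of no previous construction of an untilting isomorphism on $K_0$.

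### New results

Let $(R,R^+)$ be a perfectoid Tate pair, not necessarily over a field, and put $S=R^{\flat+}$. Choose a pseudo-uniformizer $t\in S$ with $p\in(t^\sharp)^2R^+$. Define
$$B^+=\big(W(S)[u]/(p-[t]u)\big)^\wedge_{[t]},\qquad B=B^+[1/[t]].$$
This is the ring of the Fargues–Fontaine disc $|p|\le|[t]|\ne0$. There are ring maps $B\to R^\flat$, with $[x]\mapsto x$ and $u\mapsto0$, and $B\to R$, with $[x]\mapsto x^\sharp$ and $u\mapsto p/t^\sharp$.

**Theorem A.** *Both maps*
$$K_0(R^\flat)\longleftarrow K_0(B)\longrightarrow K_0(R)$$
*are isomorphisms, and likewise for $\operatorname{Pic}$ and $SK_1$. The resulting isomorphism of $\lambda$-rings $K_0(R^\flat)\cong K_0(R)$ is natural in $R$ and independent of $t$ and $R^+$.*

For general spaces we use continuous K-theory, introduced by Morrow and developed in [KST]. Let $K$ denote nonconnective algebraic K-theory and let $\varpi=t^\sharp$. Put
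$$K^{\rm cont}(R)=\Big(\lim_nK(R^+/\varpi^n)\Big)\sqcup_{K(R^+)}K(R),\qquad K^{\rm cont}(X)=\lim_UK^{\rm cont}(\mathcal O(U)),$$
where $U$ runs over the affinoid perfectoid opens of $X$. By analytic descent ([And]; see also [DYZ, §4]), this is the usual K-theory of the adic space $X$. Every vector bundle on $X$ has a class in its $\pi_0$.

Let $\widetilde K(X)$ be the fibre of the rank map $K^{\rm cont}(X)\to R\Gamma(X,\mathbb Z)$. There is a surjection $\det:\widetilde K_0(X)\to\operatorname{Pic}X$. Both maps are described in §7.

**Theorem B.** *Let $X$ be any perfectoid space over a perfectoid field, or more generally over an affinoid perfectoid base. Fix $t$ as above on the base.*

1. *There is an equivalence of spectra $\Theta:\widetilde K(X^\flat)\simeq\lim_p\widetilde K(X)$, natural in $X$. Hence, for every $i\in\mathbb Z$, there is an exact sequence*
$$0\to{\lim}^1_p\,\widetilde K_{i+1}(X)\to\widetilde K_i(X^\flat)\xrightarrow{\ \Theta\ }{\lim}_p\widetilde K_i(X)\to0 .$$
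2. *On $\widetilde K_0$ we have $\det\circ\,\Theta=\theta\circ\det$.*
3. *If $X$ is affinoid perfectoid, the first component $\Theta_0:\widetilde K_i(X^\flat)\to\widetilde K_i(X)$ is an isomorphism for $i\le0$. For $i=0$ it is the isomorphism of Theorem A.*

In particular, $\widetilde K_0(R)$ is uniquely $p$-divisible for every perfectoid Tate ring. Theorems A and B recover (1); see Remark 7.3. The $\lim^1$ term cannot be omitted; see §9.

Now let $R$ be a perfectoid algebra over a perfectoid field $F$, with Berkovich spectrum $\mathcal M(R)$. Let $d(R)$ be the supremum, over $x\in\mathcal M(R)$, of the transcendence degree of the residue field of $\mathcal H(x)$ over that of $F$. For example, $d(R)\le d$ if $\operatorname{Spa}R$ is pro-étale over a rigid space of dimension $d$.

**Theorem C.** *If $n=1$ or $n>d(R)$, then the isomorphism of Theorem A restricts to a bijection between the isomorphism classes of rank $n$ projective modules over $R^\flat$ and over $R$.*

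This covers all ranks when $d(R)\le1$. For $2\le n\le d(R)$, I do not know whether such a bijection exists.

### Method

We introduce a spectrum $Q(R^+)$ with $\pi_0Q(R^+)=K_0(R)$ that depends only on the category of almost $\varpi$-torsion modules. Almost acyclicity makes $Q$ a sheaf, and its stalks can be computed by dévissage. This shows that $Q$ does not change when the disc $B$ is shrunk. Every untilt is an intersection of shrinking discs, and Theorem A follows.

## 2. Results used

Tensor products are derived throughout. We use the basic theory of perfectoid spaces [Sch1, SW]. In particular:

- Rational subsets of an affinoid perfectoid space are affinoid perfectoid, and $\mathcal O^+$ is almost acyclic on them.
- If $t^\sharp$ divides $p$, then $\sharp$ induces an isomorphism $R^{\flat+}/t\cong R^+/t^\sharp$.
- The map from $\mathcal O^+_{X,x}$ to the valuation ring $k(x)^+$ is an isomorphism modulo a pseudo-uniformizer.

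Besides standard facts from [Wei] and [TT], we use the following.

**(K1)** [Ef]; see also [And, §2]. K-theory extends to dualizable stable $\infty$-categories, with $K(D(A))=K(A)$. Suppose a functor $\mathcal C\to\mathcal D$ between such categories has a fully faithful, colimit-preserving right adjoint. Then its kernel $\mathcal N$ is dualizable, and $K(\mathcal N)\to K(\mathcal C)\to K(\mathcal D)$ is a fibre sequence.

**(K2)** [KM, Theorem 3.3], [AMM, §2]. If $V$ is a valuation ring, then $V[v_1,\dots,v_r]$ is coherent, $K(V)$ is connective, and $K(V)\simeq K(V[v_1,\dots,v_r])$.

**(K3)** [AMM, Theorem 1.5]. If $S$ is a perfect $\mathbb F_p$-algebra, then $K(S)\simeq K(S[u])$.

**(K4)** [GH, Theorem A]. If $p$ is nilpotent in $A$ and $J$ is a nilpotent ideal, then each $K_i(A,J)$ is killed by a power of $p$.

**(K5)** [Hi, Kr]. For a commutative $\mathbb F_p$-algebra $A$ and $i\ge1$, Frobenius acts on $K_i(A)$ as $\psi^p=(-1)^{p-1}p\lambda^p$, and $\lambda^p$ is additive. In particular, $K_i(A)$ is uniquely $p$-divisible if $A$ is perfect.

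**(K6)** [CM, Theorem 3.12]. On a spectral space of finite Krull dimension, a sheaf of spectra with zero stalks is zero.

## 3. The invariant $Q$

A *rooted ring* is a commutative ring $A$ with a nonzerodivisor $\varpi$ and compatible roots $\varpi^{1/p^n}$. Morphisms preserve these roots. In applications, $\varpi$ will be $t$, $[t]$ or $t^\sharp$.

Put $I=I_A=\bigcup_n\varpi^{1/p^n}A$ and $\bar A=A/I$. The ideal $I$ is flat, $I^2=I$, and $I_A\otimes_AA'=I_{A'}$ for every morphism $A\to A'$. A module is *almost zero* if $I$ kills it.

For a ring map $A\to E$, define
$$Q(A;E)=K(E)\sqcup_{K(A)}K(A[1/\varpi])=\operatorname{cofib}\big(K(A\text{ on }\varpi)\to K(E)\big),$$
and put $Q(A)=Q(A;\bar A)$. For an ideal $J$ there is a fibre sequence
$$K(A,J)\to K(A[1/\varpi])\to Q(A;A/J).\tag{2}$$
The spectrum $Q(A)$ is modelled on the cofibre of $K(C_{<1})\to K(C)$ in [Sch2].

Let
$$\mathcal C(A)=\{M\in D(A): M[1/\varpi]=0,\ M\otimes_A\bar A=0\}.$$
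These categories are preserved by base change and by restriction of scalars. Since $\bar A\times A[1/\varpi]$ is an idempotent $A$-algebra, (K1) gives a natural equivalence
$$Q(A)\simeq\Sigma K(\mathcal C(A)).\tag{3}$$

Call $C\in D(A)$ *negligible* if $C\otimes_AA/\varpi$ has almost zero cohomology.

**Lemma 3.1.**

1. *If $C$ is negligible and $M\in\mathcal C(A)$, then $M\otimes_AC=0$.*
2. *If a morphism $A\to A'$ of rooted rings is an almost isomorphism modulo $\varpi$, then $Q(A)\simeq Q(A')$.*
3. *$Q$ commutes with filtered colimits.*

*Proof.* We have $M\simeq M\otimes I\otimes(A[1/\varpi]/A)[-1]$. The module $A[1/\varpi]/A$ is a filtered colimit of iterated extensions of $A/\varpi$. Also $I\otimes A/\varpi\otimes C=0$, since $I$ is flat and $I^2=I$. This proves the first statement.

For the second, the cone of $A\to A'$ is negligible, so the unit $M\to M\otimes_AA'$ is an equivalence on $\mathcal C(A)$. Restriction of scalars is conservative, so $\mathcal C(A)\simeq\mathcal C(A')$. Now apply (3).

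The third statement holds because $K$ commutes with filtered colimits. ∎

**Lemma 3.2.** *Let $A$ be a $\varpi$-adically complete rooted ring, let $R=A[1/\varpi]$, and let $J$ be $\varpi A$ or $I$. Then $K_1(A,J)=1+J$ and $K_0(A,J)=K_{-1}(A,J)=0$. Consequently*
$$\pi_0Q(A;A/J)=K_0(R),\qquad\pi_1Q(A;A/J)=K_1(R)/(1+J).$$

*Proof.* The ideal $J$ lies in the Jacobson radical, and idempotent matrices lift modulo $J$. Hence $K_1(A,J)=1+J$, the map $K_1(A)\to K_1(A/J)$ is onto, and $K_0(A)\cong K_0(A/J)$ [Wei, II.2, III.2]. By (2) and the nil-invariance of $K_{-1}$, it remains to show that $K_{-1}(A)\to K_{-1}(A/\varpi)$ is injective. We lift idempotents, in the spirit of [Dr].

Let $CA$ be the ring of row- and column-finite $\mathbb N\times\mathbb N$ matrices over $A$. Let $C'A$ be its quotient by the ideal of finite matrices. Then $K_0(CA)=0$, and $K_{-1}(A)=K_0(C'A)$ naturally in $A$ [Wei, III.4]. In particular, free modules have class zero in $K_0(C'A)$.

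Let $e$ be an idempotent matrix over $C'A$ whose class vanishes over $C'(A/\varpi)$. Add identity and zero blocks to $e$, and conjugate by a lift of a product of elementary matrices. In this way we may assume that $e$ reduces to $e_0=\operatorname{diag}(1,\dots,1,0,\dots,0)$.

Lift $e$ to a matrix $\varepsilon$ over $CA$. After changing $\varepsilon$ by a finite matrix, we have $\varepsilon\equiv e_0\pmod\varpi$. Then $\delta=\varepsilon^2-\varepsilon$ is a finite matrix with entries in $\varpi A$.

Let $h\in z\mathbb Z[[z]]$ solve $(1+4z)(h-h^2)=z$. The series $h(\delta)$ converges to a finite matrix commuting with $\varepsilon$. Since $(1-2\varepsilon)^2=1+4\delta$, the matrix $\varepsilon+(1-2\varepsilon)h(\delta)$ is an idempotent lifting $e$. So $[e]$ comes from $K_0(CA)=0$. ∎

**Lemma 3.3.** *In the same situation, put $K^{\rm cont}(R)=\lim_nQ(A;A/\varpi^n)$. Then $K_i(R)\cong K_i^{\rm cont}(R)$ for $i=0,1$. The maps $K^{\rm cont}(R)\to Q(A;A/\varpi)\to Q(A)$ are isomorphisms on $\pi_i$ for $i\le0$, and are onto on $\pi_1$.*

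*Proof.* The fibre of $Q(A;A/\varpi^n)\to Q(A)$ is $N_n=K(A/\varpi^n,I/\varpi^nA)$. The ideal is nil, so $\pi_iN_n=0$ for $i\le0$ and $\pi_1N_n=1+I/\varpi^nA$.

The map $N_{n+1}\to N_n$ is onto on $\pi_1$. It is also onto on $\pi_2$, because $\pi_1$ of its fibre is $1+\varpi^nA/\varpi^{n+1}A$, which injects into $\pi_1N_{n+1}$. Thus $N=\lim N_n$ has $\pi_iN=0$ for $i\le0$ and $\pi_1N=1+I$.

By Lemma 3.2, $K(A,I)\to N$ is an isomorphism on $\pi_{-1}$, $\pi_0$ and $\pi_1$. The assertions now follow from the five lemma and Lemma 3.2. ∎

## 4. Descent

We will use the following observation twice.

(∗) *If $P$ is a perfect ring of definition of a Tate ring $R$, with pseudo-uniformizer $t\in P$, then $R^\circ/P$ is almost zero.*

Indeed, if $t^Nf^{p^k}\in P$ for all $k$, then $t^{N/p^k}f\in P$ for all $k$.

**Proposition 4.1.** *Let $X$ be an affinoid perfectoid space of characteristic $p$ with pseudo-uniformizer $t$, and put $S_U=\mathcal O^+(U)$. Let $U\mapsto A_U$ be a presheaf of rooted rings on the rational subsets of $X$. Suppose that, naturally in $U$,*
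$$A_U/\varpi\cong(S_U/t)[v_1,\dots,v_r],\qquad\varpi^{1/p^n}\mapsto t^{1/p^n}.$$
*Then $U\mapsto Q(A_U)$ is the restriction of a sheaf of spectra on $X$.*

*Proof.* **Step 1.** We show that for rational subsets $U,U'\subset W$ and $M\in\mathcal C(A_U)$,
$$M\otimes_{A_W}A_{U'}\simeq M\otimes_{A_U}A_{U\cap U'}.\tag{4}$$

The derived tensor product $P=S_U\otimes_{S_W}S_{U'}$ is an ordinary perfect ring [BS1, Lemma 3.16]. Its $t$-power torsion is almost zero, because $P$ is reduced. The $t$-adic completion of $P$ modulo this torsion is a perfect ring of definition of the Tate ring $\mathcal O(U\times_WU')=\mathcal O(U\cap U')$. By (∗), the map
$$S_U/t\otimes_{S_W/t}S_{U'}/t\to S_{U\cap U'}/t$$
is an almost quasi-isomorphism. Adjoining the variables $v_i$ shows that $A_U\otimes_{A_W}A_{U'}\to A_{U\cap U'}$ has negligible cone. Lemma 3.1 gives (4).

**Step 2.** Fix rational subsets $U_1,\dots,U_m$. For rational $W$ and $0\le k\le m$, put
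$$\mathcal C_k(W)=\{M\in\mathcal C(A_W):M\otimes_{A_W}A_{W\cap U_i}=0\text{ for }i\le k\}.$$
Let $W'\subset W$ be rational. By (4), restriction of scalars carries $\mathcal C_k(W')$ into $\mathcal C_k(W)$. By (4) with $U=U'=W'$, it is fully faithful. It preserves colimits and is right adjoint to base change.

The kernel of $\mathcal C_{k-1}(W)\to\mathcal C_{k-1}(W\cap U_k)$ is $\mathcal C_k(W)$. By induction and (K1), all these categories are dualizable, and there are fibre sequences, natural in $W$,
$$K(\mathcal C_k(W))\to K(\mathcal C_{k-1}(W))\to K(\mathcal C_{k-1}(W\cap U_k)).$$
For $T\subset\{1,\dots,m\}$ put $W_T=W\cap\bigcap_{i\in T}U_i$. It follows that $K(\mathcal C_m(W))$ is the total fibre of the cube $T\mapsto K(\mathcal C(A_{W_T}))$.

**Step 3.** Suppose the $U_i$ cover $W$. By almost acyclicity of $\mathcal O^+$, the augmented alternating Čech complex
$$A_W\to\prod_{|T|=1}A_{W_T}\to\prod_{|T|=2}A_{W_T}\to\cdots$$
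is negligible. Its tensor product with $M\in\mathcal C_m(W)$ is therefore zero. This tensor product is also $M$, since every term after the first contributes zero. Hence $\mathcal C_m(W)=0$.

By (3), $Q(A_U)$ satisfies descent for finite rational covers. Rational subsets form a basis of quasi-compact opens closed under intersection, so this suffices [Lur, Proposition 1.1.4.4]. ∎

## 5. Valuation rings

This section adapts the dévissage of [AMM, §2]. Let $V$ be a perfect valuation ring of characteristic $p$, and let $t\in V$ be a nonzero nonunit. Call a $W(V)$-algebra $A$ *good* if:

- $\varpi=[t]$ is a nonzerodivisor in $A$, and $p\in\varpi A$;
- the $V/t$-algebra $A/\varpi$ is a polynomial ring in finitely many variables, some of which may be inverted.

Then $A/\varpi$ is coherent by (K2). Write $G(A/\varpi)$ for the connective K-theory of its abelian category of finitely presented modules.

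**Lemma 5.1.** *If $A$ is good, then every finitely presented $A/\varpi$-module is perfect over $A$. The resulting map $G(A/\varpi)\to K(A\text{ on }\varpi)$ is an equivalence.*

*Proof.* Let $e$ be the number of variables. A finitely presented $A/\varpi$-module is pseudo-coherent over $A/\varpi$, hence over $A$. A pseudo-coherent complex whose derived fibres lie in a fixed finite range of degrees is perfect [St, Tag 068V]. So for the first claim it suffices to show that $\kappa(\mathfrak q)$ has flat dimension at most $e+1$ over $A$, for each prime $\mathfrak q\ni\varpi$.

Let $\mathfrak p\ni t$ be the prime of $V$ below $\mathfrak q$. Let $J$ be the union of the ideals $[b]A$, for $b\in\mathfrak p$ dividing $t$. Each such $[b]$ divides $\varpi$, so it is a nonzerodivisor. Hence $J$ is flat, and $A/J$ has flat dimension at most one.

The ring $A/J$ is a partially Laurent polynomial ring over $V/\mathfrak p$. Inverting the nonzero elements of $V/\mathfrak p$ gives a ring of global dimension $e$, and $\kappa(\mathfrak q)$ is a module over this localization. This proves the bound.

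Let $\mathcal T$ be the abelian category of coherent $A$-modules killed by a power of $\varpi$. Each object has a finite filtration whose quotients are finitely presented $A/\varpi$-modules, so it is perfect. Conversely, $\operatorname{Perf}(A\text{ on }\varpi)$ is the thick subcategory generated by the coherent module $A/\varpi$, so its objects have cohomology in $\mathcal T$.

Thus $\operatorname{Perf}(A\text{ on }\varpi)$ has a bounded t-structure with heart $\mathcal T$. By the theorem of the heart [Bar], its connective K-theory is that of $\mathcal T$. By Quillen's dévissage, this is $G(A/\varpi)$.

It remains to treat negative degrees. By the Bass construction [TT, §6], for $r\ge1$ the group $K_{-r}(A\text{ on }\varpi)$ is a quotient of the cokernel of
$$K_0(A[z_1,\dots,z_r]\text{ on }\varpi)\to K_0(A[z_1^{\pm1},\dots,z_r^{\pm1}]\text{ on }\varpi).$$
Both rings are good, so this is the map on $G_0$ induced by a localization. It is onto, because finitely presented modules extend across a localization. ∎

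**Proposition 5.2.** *Let $A\to A'$ be a map of good $W(V)$-algebras whose reductions modulo $\varpi$ are polynomial rings over $V/t$. Then $Q(A)\simeq Q(A')$.*

*Proof.* The exact functor $M\mapsto M\otimes_{V/t}A/\varpi$ gives a map
$$\iota_A:G(V/t)\to G(A/\varpi)\simeq K(A\text{ on }\varpi).$$
Write $A/\varpi=(V/t)[\underline v]$, and apply Lemma 5.1 to the good algebras $V$ and $V[\underline v]$. This identifies the first arrow with $K(V\text{ on }t)\to K(V[\underline v]\text{ on }t)$. That map is an equivalence by (K2), applied to $V$ and $V[1/t]$. So $\iota_A$ is an equivalence, and so is $\iota_{A'}$.

Since $A/\varpi\otimes_AA'=A'/\varpi$, we have
$$(M\otimes_{V/t}A/\varpi)\otimes_AA'\simeq M\otimes_{V/t}A'/\varpi$$
naturally in $M$. Thus base change carries $\iota_A$ to $\iota_{A'}$, and $K(A\text{ on }\varpi)\simeq K(A'\text{ on }\varpi)$.

Finally, $\bar A\to\bar A'$ is a map of polynomial algebras over the valuation ring $\bar V=V/\sqrt{tV}$. It induces an equivalence on K-theory by (K2). Taking cofibres proves the claim. ∎

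## 6. Proof of Theorem A

Let $S$ be a perfect $\mathbb F_p$-algebra with a nonzerodivisor $t$, and let $c_1,c_2,\ldots\in S$. For $n\ge1$ put
$$D_n(S)=W(S)[v_n]\Big/\Big(p-\sum_{j=1}^{n-1}[c_j][t]^j-[t]^nv_n\Big).$$
Define $D_n(S)\to D_{n+1}(S)$ by $v_n\mapsto[c_n]+[t]v_{n+1}$.

The sequence $([t],p)$ is regular in $W(S)[v_n]$, and the relation $g$ defining $D_n(S)$ is congruent to $p$ modulo $[t]$. So an equation $[t]x=gy$ forces $[t]\mid y$, and then $g\mid x$. Hence $D_n(S)$ is a rooted ring with $\varpi=[t]$, and
$$D_n(S)/\varpi=(S/t)[v_n].\tag{5}$$

**Proposition 6.1.** *The map $Q(D_1(S))\to Q(D_n(S))$ is an equivalence.*

*Proof.* Let $\Phi(S)$ be the fibre, regarded as a functor of $(S,t,c_1,\dots,c_{n-1})$. By (5) and Lemma 3.1, $\Phi$ inverts maps that are almost isomorphisms modulo $t$. It also commutes with filtered colimits, because $\operatorname{colim}D_n(S_i)\to D_n(\operatorname{colim}S_i)$ is an isomorphism modulo $\varpi$. We may therefore assume that $S$ is the perfection of an $\mathbb F_p$-algebra with finitely many generators, say $N$ of them.

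Let $\widehat S$ be the $t$-adic completion. Let $X$ be the affinoid perfectoid space attached to $\widehat S[1/t]$ and the integral closure of $\widehat S$. By (∗), $\Phi(S)\simeq\Phi(\mathcal O^+(X))$.

The points of $X$ are valuations on fields of transcendence degree at most $N$ over $\mathbb F_p$, so they have rank at most $N$. In an analytic adic space, every generization of a point is a coarsening of its valuation. So $X$ has finite Krull dimension.

By Proposition 4.1, $U\mapsto\Phi(\mathcal O^+(U))$ defines a sheaf on $X$. Its stalk at $x$ is $\Phi(\mathcal O^+_{X,x})\simeq\Phi(k(x)^+)$, which vanishes by Proposition 5.2. By (K6), the sheaf is zero. ∎

We return to the notation of Theorem A.

**Theorem 6.2.** *The maps $S\leftarrow B^+\to R^+$ induce equivalences on $Q(-)$ and on $K(-\text{ on }\varpi)$.*

*Proof.* It suffices to treat $B^+\to R^+$, since the other map is the case $R=R^\flat$.

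The ring $R^+$ is $t^\sharp$-adically complete, and $\sharp$ is onto modulo $t^\sharp$. So we can write
$$p=\sum_{j\ge1}c_j^\sharp(t^\sharp)^j,\qquad c_j\in S.$$
Use these $c_j$ to define $D_n(S)$. There are compatible maps
$$D_n(S)\to R^+,\qquad[x]\mapsto x^\sharp,\qquad v_n\mapsto\sum_{j\ge n}c_j^\sharp(t^\sharp)^{j-n}.$$
Modulo $\varpi$, the transition map sends $v_n$ to the constant $c_n$. Therefore
$$\operatorname{colim}_nD_n(S)/\varpi=S/t=R^+/\varpi .$$
Also, $B^+$ is the completion of $D_1(S)$. Lemma 3.1 and Proposition 6.1 now give
$$Q(B^+)\simeq Q(D_1(S))\simeq\operatorname{colim}_nQ(D_n(S))\simeq Q(R^+).$$

The map $\overline{B^+}=\bar S[u]\to\overline{R^+}=\bar S$ induces an equivalence on K-theory by (K3). The assertion about supports follows, since $K(A\text{ on }\varpi)$ is the fibre of $K(\bar A)\to Q(A)$. ∎

*Proof of Theorem A.* Apply Lemma 3.2 to the complete rooted rings $S$, $B^+$ and $R^+$. Taking $\pi_0$ in Theorem 6.2 gives the isomorphisms on $K_0$. They are induced by ring maps, so they respect products and exterior powers.

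Taking $\pi_1$, and using the natural decomposition $K_1=(\text{units})\oplus SK_1$, gives the isomorphisms on $SK_1$. The assertion for $\operatorname{Pic}$ follows because $L\mapsto[L]$ and $\det$ make it a natural retract of $K_0$, as a functor to sets.

If $t'\mid t$ are two permitted choices, then $u'\mapsto[t/t']u$ defines a map $B_{t'}\to B_t$ compatible with the maps to $R$ and $R^\flat$. Any two choices are divisible by a third, so the isomorphisms do not depend on $t$. They are natural in $(R,R^+)$ by construction. Comparison with $(R,R^\circ)$ gives independence of $R^+$. ∎

## 7. Proof of Theorem B

For an affinoid perfectoid open $U\subset X$, put $A_U=\mathcal O^+(U)$, let $S_U$ be its tilt, and form $B_U^+$. Put $E_U=A_U/\varpi=S_U/t$. Since $p\in\varpi^2A_U$, the two maps $B_U^+\to E_U$ both kill $u$, so they agree.

We obtain presheaves of spectra
$$\mathcal K^\flat\to\mathcal Q^\flat\xleftarrow{\ \sim\ }\mathcal Q\xrightarrow{\ \sim\ }\mathcal Q^\sharp\leftarrow\mathcal K^\sharp,\tag{6}$$
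whose values on $U$ are, in order,
$$K^{\rm cont}(U^\flat),\quad Q(S_U;E_U),\quad Q(B_U^+;E_U),\quad Q(A_U;E_U),\quad K^{\rm cont}(U).$$
The middle arrows are equivalences by the assertion about supports in Theorem 6.2. Extend each presheaf to all opens by taking the limit over the affinoid perfectoid opens inside. This does not change stalks.

### Rank and determinant

By Lemma 3.3, the homotopy sheaves of $\mathcal K^\sharp$ in degrees $0$ and $1$ are $\mathbb Z$ and $\mathcal O_X^\times$. In negative degrees, their stalks are the homotopy groups of $Q(k(x)^+)$. This is a pushout of K-theory spectra of valuation rings, so it is connective by (K2). The same statements hold for $\mathcal K^\flat$, with $\mathcal O_{X^\flat}^\times$ in degree $1$. By Lemma 3.3, every arrow in (6) is an isomorphism on homotopy sheaves in degrees $\le0$.

So for each presheaf $\mathcal F$ in (6), the truncation $\tau_{\le0}$ of its sheafification is $R\Gamma(-,\mathbb Z)$. This defines the rank map. Let $\widetilde{\mathcal F}$ be its fibre, which is functorial in $\mathcal F$.

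The truncation $\tau_{\le1}$ of the sheafification of $\widetilde{\mathcal K}^\sharp$ is $R\Gamma(-,\mathcal O_X^\times)[1]$. This defines $\det:\widetilde K_0(X)\to\operatorname{Pic}X$. It is the usual determinant on classes of vector bundles, since the usual determinant identifies $K_1$ of a local ring with its units. It is onto, since $\det([L]-1)=L$.

**Lemma 7.1.** *The outer arrows of (6), and the induced arrows between the presheaves $\widetilde{\mathcal F}$, become equivalences after applying $\lim_p$.*

*Proof.* Their fibres are limits of spectra of the form $K(A_U/\varpi^n,(\varpi))$ or $K(S_U/t^n,(t))$. By (K4), each homotopy group of such a spectrum is killed by a power of $p$. So $\lim_p$ annihilates it. Finally, $\lim_p$ commutes with limits. ∎

**Lemma 7.2.** *Multiplication by $p$ is invertible on $\widetilde{\mathcal K}^\flat$.*

*Proof.* We must show that $\mathcal K^\flat/p\to R\Gamma(-,\mathbb Z/p)$ is an equivalence. Both sides are limits of their values on affinoid perfectoid opens. So we may assume that $X$ is affinoid perfectoid and work on rational subsets $U$. Write $S=S_U$.

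We first show that
$$\mathcal K^\flat(U)/p\simeq Q(S)/p.\tag{7}$$
By nil-invariance in degrees $\le0$, the fibre of $\mathcal K^\flat(U)\to Q(S)$ is the fibre of
$$\lim_k\tau_{\ge1}K(S/t^{p^k})\to\tau_{\ge1}K(\bar S).$$
The target vanishes modulo $p$ by (K5).

Taking $p^k$-th roots identifies the tower $(S/t^{p^k})_k$ with the tower of Frobenius maps on $S/t$. By (K5), Frobenius kills both $K_i(S/t)/p$ and $K_i(S/t)[p]$ for $i\ge1$. Its square therefore kills every homotopy group of $(\tau_{\ge1}K(S/t))/p$. So the source also vanishes modulo $p$, and (7) follows.

By (7) and Proposition 4.1, $\mathcal K^\flat/p$ is a sheaf on rational subsets. The rings $S$, $\bar S$ and $S[1/t]$ are perfect, so (K5) gives $\pi_i(Q(S)/p)=0$ for $i>2$. A map between sheaves of spectra that are uniformly bounded above is an equivalence if it is one on stalks.

The stalk at $x$ is $Q(V)/p$, where $V=k(x^\flat)^+$. Each of $V$, $\bar V$ and $V[1/t]$ is a perfect valuation ring. By (K2) and (K5), its K-theory modulo $p$ is $\mathbb Z/p$, via the rank. Hence $Q(V)/p\simeq\mathbb Z/p$ via the rank. ∎

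*Proof of Theorem B.* **Part 1.** The two lemmas and (6) give equivalences
$$\widetilde{\mathcal K}^\flat\simeq{\lim}_p\widetilde{\mathcal K}^\flat\simeq{\lim}_p\widetilde{\mathcal Q}^\flat\simeq{\lim}_p\widetilde{\mathcal Q}^\sharp\simeq{\lim}_p\widetilde{\mathcal K}^\sharp .$$
Define $\Theta$ to be the composite. The exact sequence is the Milnor sequence. By construction, $\Theta_0$ commutes with the maps to $\mathcal Q^\flat\simeq\mathcal Q^\sharp$.

**Part 3.** Let $X=\operatorname{Spa}(R,R^+)$. By Lemma 3.3, the fibres of the outer arrows of (6), evaluated on $X$, have no homotopy in degrees $\le0$. So $\Theta_0$ is an isomorphism in these degrees.

The restrictions of a class $y\in K_0(B)$ to $R^\flat$ and to $R$ have the same image in $\pi_0\mathcal Q^\flat(X)\cong\pi_0\mathcal Q^\sharp(X)$, because both come from the image of $y$ in $\pi_0\mathcal Q(X)$. So on $\widetilde K_0$, the map $\Theta_0$ is that of Theorem A.

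**Part 2.** Let $U=\operatorname{Spa}(R,R^+)$ be an affinoid perfectoid open, and let $f\in R^{\flat\times}$. The Teichmüller unit $[f]\in B^\times$ restricts to $f$ and to $f^\sharp$. Thus $\Theta_0(f)$ and $f^\sharp$, viewed in $K_1(R)$, have the same image in
$$\pi_1\mathcal Q^\sharp(U)=K_1(R)/(1+\varpi R^+).$$
So $f\mapsto\Theta_0(f)/f^\sharp$ is a homomorphism from the $p$-divisible group $R^{\flat\times}$ to $1+\varpi R^+$. It is trivial, because $(1+\varpi^kR^+)^p\subset1+\varpi^{k+1}R^+$ for all $k\ge1$.

Therefore $\Theta_0$ induces $\sharp:\mathcal O_{X^\flat}^\times\to\mathcal O_X^\times$ on the first homotopy sheaves. Truncating gives $\det\circ\,\Theta_0=\theta_0\circ\det$. Applying this to $p^{-n}x$, for $x\in\widetilde K_0(X^\flat)$ and all $n$, gives $\det\circ\,\Theta=\theta\circ\det$. ∎

**Remark 7.3.** These theorems imply the known results in rank one. By Theorem B, the isomorphism $\operatorname{Pic}R^\flat\cong\operatorname{Pic}R$ of Theorem A is $\theta_0$. The map $\Theta$ is injective on $\widetilde K_0(R^\flat)$, so $\lim^1_pK_1(R)=0$, and hence $\lim^1_pR^\times=0$.

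Together with $R^{\flat\times}=\lim_pR^\times$, this says that the Picard groupoid of $R^\flat$ is the homotopy limit along $p$ of that of $R$. Both sides are stacks, so the same holds for every perfectoid space. Taking $\pi_0$ gives (1), which contains the injectivity theorem of [DH1].

## 8. Proof of Theorem C

Let $R$ be a perfectoid algebra over a perfectoid field $F$. Tilting identifies $\mathcal M(R)$ with $\mathcal M(R^\flat)$ and replaces each $\mathcal H(x)$ by its tilt. It preserves residue fields, so $d(R)=d(R^\flat)$.

We prove splitting and cancellation above this dimension, using Rieffel's idea of topological stable rank [Ri]. An element of a finite projective module is *unimodular* if some linear form sends it to $1$.

**Lemma 8.1.** *If $P$ is projective of constant rank $n>d(R)$, then its unimodular elements are dense.*

*Proof.* Every maximal ideal of $R$ is the kernel of a point of $\mathcal M(R)$. So $s\in P$ is unimodular exactly when it vanishes nowhere on $\mathcal M(R)$.

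Cover $\mathcal M(R)$ by finitely many compact sets $Z=\{|f|\ge c\}$, with $c>0$, such that $P[1/f]$ has a basis $e_1,\dots,e_n\in P$. The elements of $P$ that vanish nowhere on $Z$ form an open set, by compactness. It suffices to prove that this set is dense.

Write $s=\sum s_ie_i$ in $P[1/f]$. The map $(s_i):Z\to\mathbb A_F^{n,\rm an}$ has compact, hence closed, image $Z'$. Let $r\in|F^\times|$, and let $\eta_r$ be the Gauss point of polyradius $(r,\dots,r)$. The residue field of $\mathcal H(\eta_r)$ has transcendence degree $n>d(R)$, so $\eta_r\notin Z'$.

On the other hand, $\eta_r$ lies in the closure of $\{a\in F^n:|a_i|\le r\}$. To see this, take finitely many nonzero polynomials $g=\sum c_\nu T^\nu$. Choose $\rho\in|F^\times|^n$ close to $(r,\dots,r)$, with $\rho_i\le r$, such that the nonzero terms of each $g$ have distinct sizes $|c_\nu|\rho^\nu$. This is possible because $|F^\times|$ is dense in $\mathbb R_{>0}$ and only finitely many hyperplanes in $\log\rho$ are excluded. If $|a_i|=\rho_i$, then $|g(a)|=\max|c_\nu|\rho^\nu$, which is close to $|g(\eta_r)|$.

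So some $a\in F^n$ with all $|a_i|\le r$ lies outside $Z'$. Then $s-\sum a_ie_i$ vanishes nowhere on $Z$. Letting $r\to0$ proves density. ∎

**Lemma 8.2.** *If $P$ has constant rank greater than $d(R)$ and $R\oplus P'\cong R\oplus P$, then $P'\cong P$.*

*Proof.* The module $P'$ is the quotient of $R\oplus P$ by a unimodular element $(a,v)$. It suffices to move this element to $(1,0)$ by an automorphism.

Choose $b\in R$ and $\phi\in P^\vee$ with $ba+\phi(v)=1$. By Lemma 8.1, choose $\delta\in P$ such that $v+\delta$ is unimodular and $1+\phi(\delta)$ is a unit. Then $g(y)=y+\phi(y)\delta$ is an automorphism of $P$, and $v+\delta=g(v)+ab\delta$. Hence
$$v'=g^{-1}(v+\delta)=v+ab\,g^{-1}(\delta)$$
is unimodular. Elementary automorphisms now give $(a,v)\mapsto(a,v')\mapsto(1,v')\mapsto(1,0)$. ∎

*Proof of Theorem C.* The case $n=1$ is part of Theorem A. Let $n>d(R)$.

A class of rank $n$ in $K_0(R)$ has the form $[P]-m$, with $P$ of rank $n+m$. By Lemma 8.1 we can split off $R^m$ from $P$, so the class is represented by a module of rank $n$. By Lemma 8.2 this module is unique up to isomorphism. The same holds over $R^\flat$.

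Finally, a class $x$ has constant rank $n$ exactly when $x-n\in\widetilde K_0$. By Theorem B, the isomorphism of Theorem A preserves this condition. ∎

## 9. The $\lim^1$ term is necessary

Let $F=\mathbb C_p$. Choose $\epsilon\in F^\flat$ with $\epsilon^\sharp=1$ and $(\epsilon^{1/p})^\sharp\ne1$. Let $Y$ be the product of $\operatorname{Spa}F\langle T^{\pm1/p^\infty}\rangle$ with the perfectoid multiplicative group with coordinates $z^{1/p^n}$. Define an automorphism by
$$\sigma(T^\alpha z^\beta)=(\epsilon^\alpha t^\beta)^\sharp\,T^\alpha z^\beta,\qquad\alpha,\beta\in\mathbb Z[1/p].$$
It multiplies $|z|$ by $|t^\sharp|<1$. As for the Tate curve, the quotient $X=Y/\sigma^{\mathbb Z}$ is a quasi-compact perfectoid space.

A monomial is invariant exactly when $\beta=0$ and $\alpha\in\mathbb Z$. Thus $\mathcal O(X)=F\langle T^{\pm1}\rangle$. The exponent of the dominant monomial of a unit exhibits $\mathbb Z$ as a direct summand of $\mathcal O(X)^\times$. In turn, $\mathcal O(X)^\times$ is a direct summand of $\widetilde K_1(X)$, by the determinant.

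Since $\lim^1_p\mathbb Z=\mathbb Z_p/\mathbb Z\ne0$, the first term is nonzero both in (1) and in Theorem B for $i=0$. So neither $\theta$ nor $\Theta:\widetilde K_0(X^\flat)\to\lim_p\widetilde K_0(X)$ is injective for this $X$.

## References

- [AMM] B. Antieau, A. Mathew, M. Morrow, *The K-theory of perfectoid rings*, Doc. Math. 27 (2022).
- [And] G. Andreychev, *K-Theorie adischer Räume*, arXiv:2311.04394.
- [Bar] C. Barwick, *On exact ∞-categories and the Theorem of the Heart*, Compos. Math. 151 (2015).
- [BS1] B. Bhatt, P. Scholze, *Projectivity of the Witt vector affine Grassmannian*, Invent. Math. 209 (2017).
- [BS2] B. Bhatt, P. Scholze, *Prisms and prismatic cohomology*, Ann. of Math. 196 (2022).
- [CM] D. Clausen, A. Mathew, *Hyperdescent and étale K-theory*, Invent. Math. 225 (2021).
- [DH1] G. Dorfsman-Hopkins, *Projective geometry for perfectoid spaces*, arXiv:1910.05487.
- [DH2] G. Dorfsman-Hopkins, *Untilting line bundles on perfectoid spaces*, arXiv:2102.04354.
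- [Dr] V. Drinfeld, *Infinite-dimensional vector bundles in algebraic geometry*, in The Unity of Mathematics, Birkhäuser, 2006.
- [DYZ] C. Dahlhausen, C. Yaylali, Y. Zhou, *Representability of continuous K-theory in rigid analytic motivic $\mathbb A^1$-homotopy theory*, arXiv:2608.06209.
- [Ef] A. Efimov, *K-theory and localizing invariants of large categories*, arXiv:2405.12169.
- [GH] T. Geisser, L. Hesselholt, *On the relative and bi-relative algebraic K-theory of rings of finite characteristic*, J. Amer. Math. Soc. 24 (2011).
- [Heu] B. Heuer, *Line bundles on perfectoid covers: case of good reduction*, arXiv:2105.05230.
- [Hi] H. Hiller, *λ-rings and algebraic K-theory*, J. Pure Appl. Algebra 20 (1981).
- [KM] S. Kelly, M. Morrow, *K-theory of valuation rings*, Compos. Math. 157 (2021).
- [Kr] C. Kratzer, *λ-structure en K-théorie algébrique*, Comment. Math. Helv. 55 (1980).
- [KST] M. Kerz, S. Saito, G. Tamme, *K-theory of non-archimedean rings I*, Doc. Math. 24 (2019).
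- [Lur] J. Lurie, *Spectral Algebraic Geometry*.
- [Ri] M. Rieffel, *Dimension and stable rank in the K-theory of C\*-algebras*, Proc. London Math. Soc. 46 (1983).
- [Sch1] P. Scholze, *Perfectoid spaces*, Publ. Math. IHÉS 116 (2012).
- [Sch2] P. Scholze, *Berkovich motives*, arXiv:2412.03382.
- [St] *The Stacks Project*.
- [SW] P. Scholze, J. Weinstein, *Berkeley Lectures on p-adic Geometry*, Princeton, 2020.
- [TT] R. Thomason, T. Trobaugh, *Higher algebraic K-theory of schemes and of derived categories*, in The Grothendieck Festschrift III, 1990.
- [Vez] A. Vezzani, *A motivic version of the theorem of Fontaine and Wintenberger*, arXiv:1405.4548.
- [Wei] C. Weibel, *The K-book*, AMS, 2013.
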